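\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem_intro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
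\numberwithin{equation}{section}

\begin{document}

\title[Boundary realizations in higher rank]
{Boundary Realizations in Higher Rank:\\ Products of Trees and Real Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 22D10, 43A65. Secondary: 22E40, 46L51, 46L55}
\keywords{irreducible unitary representations; boundary realization; duplicity; lattices in products; Weyl group}

\begin{abstract}
Let $\G$ be a countable group acting on a product of $r$ trees of bounded degree and real hyperbolic spaces, for instance a Hilbert modular group or a Burger--Mozes group. Consider an irreducible unitary representation of $\G$ which cannot be realized on any of the factors. We prove that its boundary realizations form the state space of a $C^*$-algebra of dimension at most $2^r$. We obtain the same bound for the $\G$-commutant of an irreducible boundary representation, provided no subrepresentation is realized on a factor. The bound is the order of the Weyl group, and it is sharp. The duplicity conjecture of Kuhn and Steger is the case of a free group acting on one tree.
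\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a countable group acting by isometries on each of the spaces $X_1,\dots,X_r$, where every $X_i$ is a tree of bounded degree or a real hyperbolic space of dimension at least two. Put $\Om=\partial X_1\times\dots\times\partial X_r$. Besides free groups, the examples to keep in mind are irreducible lattices of higher rank: the Hilbert modular groups, more generally $SL_2$ over the $S$-integers of a global field, and the simple groups of Burger and Mozes \cite{BM}.

Representations of the crossed product $\G\ltimes C(\Om)$ are called \emph{boundary representations}. A \emph{boundary realization} of a unitary representation $(\pi,\cH)$ of $\G$ consists of
\begin{itemize}
\item a boundary representation $\rho$ on a Hilbert space $\cH'$;
\item an isometric $\G$-map $\iota:\cH\to\cH'$ whose range is cyclic for $C(\Om)$.
\end{itemize}
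It is \emph{perfect} when $\iota$ is onto. Every tempered representation has a boundary realization \cite{HKS}, and the problem is to count them.

For free groups Kuhn and Steger \cite{KS01} conjectured that an irreducible tempered representation has either one realization, perfect (\emph{monotony}) or not (\emph{oddity}), or else two perfect ones together with their convex combinations (\emph{duplicity}). Kuhn, Saliani and Steger \cite{KSS2,KSS3} verified this for the multiplicative representations of \cite{KS04}, by computing the growth of matrix coefficients. Their second paper relies on the theorems of Hebisch, Kuhn and Steger \cite{HKS}, which give duplicity and oddity under a finite trace condition. Boyer and Garncarek \cite{BG} proved monotony for representations attached to Patterson--Sullivan measures of hyperbolic groups. For lattices of higher rank the closest result is the irreducibility theorem of Cowling and Steger \cite{CS}, which concerns representations that extend to the ambient group. We know of no earlier bound for general representations of such lattices.

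For the principal series of a rank one group, the number two is the order of the Weyl group. In our situation the Weyl group has order $2^r$, and we show that this is the correct bound. As for semisimple groups, one must set aside the representations which behave like a discrete series in some factor. Say that $\pi$ is \emph{principal} if no nonzero subrepresentation carries a covariant positive operator valued probability measure on one of the spaces $X_i$ (Definition \ref{d:real}). When $r=1$ and $\G$ is infinite and acts properly, every irreducible representation is principal.

Write $m(\pi,\rho)$ for the multiplicity of $\pi$ in the restriction of $\rho$ to $\G$. Our results are as follows.

\begin{theorem_intro}\label{T1}
Let $\pi$ be an irreducible principal representation of $\G$. Then
$$\sum_\rho m(\pi,\rho)^2\le 2^r,$$
the sum being over the classes of irreducible boundary representations. The boundary realizations of $\pi$, if there are any, form a convex set isomorphic to the state space of $\bigoplus_\rho M_{m(\pi,\rho)}(\C)$. At most $2^r$ of them are perfect.
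\end{theorem_intro}

\begin{theorem_intro}\label{T2}
Let $\rho$ be an irreducible boundary representation whose restriction to $\G$ is principal. Then the commutant of $\rho(\G)$ has dimension at most $2^r$. In particular $\rho|_\G$ is a sum of at most $2^r$ irreducible representations.
\end{theorem_intro}

There is no hypothesis of discreteness, of growth, or of finite trace. The bound in Theorem \ref{T1} is attained as soon as some element of $\G$ is hyperbolic on every factor (Proposition \ref{p:sharp}). The case $r=1$ contains the conjecture of \cite{KS01} (Corollary \ref{c:one}).

The higher rank statements do not follow formally from statements about discrete groups of rank one, because an irreducible lattice acts non-properly on each factor. We deduce them from Theorem \ref{t:tree}, a form of duplicity for a group acting on a tree and on an \emph{arbitrary} von Neumann algebra.

The idea of its proof is this. Cutting a matrix coefficient along a half-tree gives an analogue of the Cauchy integral of a measure. We measure it in a weak $L^1$ sense, in place of the $\ell^2$ sense of \cite{KSS2}. An estimate in the spirit of Kolmogorov's theorem shows that this size depends continuously on all the data. If there were too many intertwiners, the size would have to vanish. That can happen only for subrepresentations of the regular representation, much as the Cauchy integral of a singular measure has a non-vanishing tail \cite{Al,HV}. The off-diagonal blocks of an intertwiner which we use are those behind the good vectors of \cite{KS01,HKS}. The identity \eqref{e:I} is a relative of the Cotlar identity of Mei and Ricard \cite{MR}; see also \cite{GPX}.

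The method needs a lattice acting suitably on a tree. It does not treat the other rank one symmetric spaces, nor simple groups of rank at least two.

\section{Boundary Representations}

We identify a tree with its set of vertices. For $0\le k\le r$ put
$$\Om_k=\partial X_1\times\dots\times\partial X_k,\qquad B_k=\G\ltimes C(\Om_k),$$
so that $B_0=C^*(\G)$ and the boundary representations are those of $B_r$.

\begin{defn}\label{d:real}
Let $Z$ be a standard Borel $\G$-space. A \emph{realization of $(\pi,\cH)$ on $Z$} is a measure $\mu$ on $Z$, with values in the positive operators on $\cH$, such that $\mu(Z)=1$ and $\pi(\gamma)\mu(E)\pi(\gamma)^{-1}=\mu(\gamma E)$ for all $\gamma$ and $E$. We call $\pi$ \emph{principal} if no nonzero subrepresentation has a realization on any $X_i$.
\end{defn}

A realization can be compressed to any subrepresentation. By Stinespring's theorem, the formula $\mu(\cdot)=\iota^*\rho(\cdot)\iota$ identifies the equivalence classes of boundary realizations with the realizations on $\Om$ \cite{HKS}. This gives them their convex structure.

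\subsection{General Results on Boundary Realizations}

\begin{lem}\label{l:convex}
Let $\pi$ be irreducible and suppose that $0<\sum_\rho m(\pi,\rho)<\infty$. Then its boundary realizations form a copy of the state space of $\bigoplus_\rho M_{m(\pi,\rho)}(\C)$. If the sum is zero there are none.
\end{lem}

\begin{proof}
Fix a unit vector $v\in\cH$ and send $(\iota,\rho)$ to the vector state of $\iota v$. This is an affine bijection onto the set of states of $B_r$ which extend the pure state of $v$. Indeed it is injective because $v$ is cyclic, and surjective by the GNS construction. That set is a closed face of the state space, so its extreme points are pure states. They therefore lie in the subset given by families of density matrices, of total trace one, on the spaces $\Hom_\G(\pi,\rho)$ with $\rho$ irreducible. This subset is compact and convex, and distinct families give distinct states. The Krein--Milman theorem finishes the proof.
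\end{proof}

\begin{prop}\label{p:sharp}
If some $\gamma_0\in\G$ is hyperbolic on every $X_i$, then $\G$ has an irreducible principal representation with $2^r$ perfect boundary realizations.
\end{prop}

\begin{proof}
Let $D$ be the subgroup fixing the $2r$ endpoints of the axes of $\gamma_0$. The signed translation lengths along these axes give a homomorphism $\ell:D\to\R^r$. If $g\notin D$ commensurates $D$, then $g^{-1}\gamma_0^ng\in D$ for some $n>0$, so $g$ preserves all the axes and reverses at least one. Thus $\ell(g^{-1}\gamma_0g)$ comes from $\ell(\gamma_0)$ by a nontrivial change of signs. For generic $s\in\R^r$ the character $\chi=e^{i\langle s,\ell\rangle}$ therefore differs at $\gamma_0$ from its conjugate by any such $g$. By Mackey's criterion \cite{Mac}, $\pi=\operatorname{Ind}_D^\G\chi$ is irreducible.

The operator $\pi(\gamma_0)$ has an eigenvector, while $\gamma_0$ preserves no probability measure on $X_i$. Hence $\pi$ is principal. For each of the $2^r$ points $\omega\in\Om$ formed from endpoints of the axes, let $F\in C(\Om)$ act as multiplication by $gD\mapsto F(g\omega)$. These are distinct perfect realizations.
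\end{proof}

\begin{rem}
Some hypothesis like ours is needed, as one sees by letting $\G$ act trivially on one factor. However, Theorem \ref{T1} applies to \emph{every} irreducible $\pi$ once we discard the factors on which $\pi$ is realized. If $\G$ is infinite and acts properly on $\prod X_i$, some factor remains.

To see this, suppose that $\pi$ is realized on every $X_i$. After averaging over unit balls in the hyperbolic factors, the realizations have bounded densities $k_i(x_i)$. Then $k_1^{1/2}\cdots k_{r-1}^{1/2}k_rk_{r-1}^{1/2}\cdots k_1^{1/2}$ is the density of a realization $\mu$ on $\prod X_i$. For compact $E$ the sum $\sum_\gamma\pi(\gamma)\mu(E)\pi(\gamma)^{-1}$ is bounded, so $\pi$ has a nonzero square summable coefficient. This is impossible for an irreducible representation of an infinite discrete group.
\end{rem}

\section{Actions on Trees and on von Neumann Algebras}\label{s:tree}

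Let $\La$ be a countable group acting on a countable tree $Y$. The letters $a,b$ denote oriented edges. We write $\bar a$ for the reverse of $a$, $\La_a$ for its stabilizer, and $Y_a$ for the half-tree into which it points.

Let $\alpha$ be an action of $\La$ on a von Neumann algebra $\cM$ with separable predual. Suppose given projections $P_a\in\cM$ such that
\begin{equation}\label{e:P}
\alpha_x(P_a)=P_{xa},\qquad P_{\bar a}=1-P_a,\qquad P_a\le P_b\ \text{ if }Y_a\subset Y_b .
\end{equation}
Let $\cN$ be the fixed point algebra of $\alpha$, and let $\cN_0$ consist of the elements of $\cN$ which commute with all the $P_a$.

\begin{defn}
A positive element $K\in\cM$ is \emph{integrable} if its \emph{orbit sum} $\sum_{x\in\La}\alpha_x(K)$ is bounded. We denote by $z$ the supremum of the supports of the integrable elements.
\end{defn}

The projection $z$ is invariant under $\alpha$ and under conjugation by the unitaries of $\cN$, so it is central in $\cN$. We always assume that the edge stabilizers act integrably, in the following sense:
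\begin{equation}\label{A}\tag{A}
\begin{gathered}\text{for each $a$, the supports of the elements of $\cM$}\\ \text{which are integrable for $\La_a$ have supremum $1$.}\end{gathered}
\end{equation}

\begin{lem}\label{l:orbit}
Every projection $p\in\cN$ with $p\le z$ is an orbit sum.
\end{lem}

\begin{proof}
If $p\ne0$ there is a nonzero integrable $K=pKp$. Let $D\in\cN$ be its orbit sum and let $q=\1_{[s,\infty)}(D)$ be nonzero, with $s>0$. Then $q\le p$ is the orbit sum of $qD^{-1/2}KD^{-1/2}q$. A maximal orthogonal family of such projections $q$ has sum $p$.
\end{proof}

\begin{thm}\label{t:tree}
Assume \eqref{A}, and suppose that $\cN_0$ is spanned by orthogonal nonzero projections $p_1,\dots,p_m$. If $p_1\not\le z$, then $\dim\cN p_1\le2$.
\end{thm}

Let $\fB$ be the unital $*$-algebra freely generated by a copy of $\cM^{\rm op}$, a unitary representation $x\mapsto U_x$ of $\La$, and one projection $R_a$ for each edge. Give it the largest $C^*$-seminorm. It acts on the standard Hilbert space $L^2(\cM)$ by
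$$u\mapsto um\quad(m\in\cM),\qquad U_xu=\alpha_x(u),\qquad R_au=P_au .$$
The commutant of this action is $\cN_0$, acting on the left. For $T\in\cN$ put
$$T_a=P_{\bar a}TP_a .$$
All the $T_a$ vanish if and only if $T\in\cN_0$.

\begin{lem}\label{l:span}
For $T\in\cN$, the projection onto the closed span of the spaces $T_bL^2(\cM)$ belongs to $\cN_0$.
\end{lem}

\begin{proof}
It clearly belongs to $\cN$. We have $[T,P_b]=T_b-T_{\bar b}$ and $T_b=[T,P_b]P_b$, so the same span is generated by the ranges of the commutators $[T,P_b]$. By \eqref{e:P}, $P_aP_b$ is a linear combination of $1$, $P_a$ and $P_b$. The identity $P_a[T,P_b]=[T,P_aP_b]-[T,P_a]P_b$ now shows that the span is invariant under $P_a$.
\end{proof}

All the analysis is contained in the next statement. It is proved in Section \ref{s:comp} when $\cM$ has an invariant trace, and in the Appendix in general.

\begin{prop}\label{p:N}
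Assume \eqref{A}. For each edge $a$ there is a function $N_a(\beta;v,u)\ge0$ of $\beta\in\fB$ and $v,u\in L^2(\cM)$ such that the following hold for all $T\in\cN$.
\begin{itemize}
\item[(N1)] $N_a$ is subadditive in $v$ and in $u$, and $N_a(\beta;v,u)\le3\sqrt\delta+7\delta$, where $\delta=\|\beta\|\,\|v\|_2\|u\|_2$.
\item[(N2)] $N_a(\beta;(T^*)_bv,u)=N_b(1;\beta T_au,v)$ for all edges $a,b$.
\item[(N3)] If $zv=0$, then $|\langle T_au,v\rangle|\le\eta+\eta^{3/2}$, where
$$\eta=N_a(1;T^*v,u)+N_a(1;v,TP_au)+N_{\bar a}(1;v,TP_au).$$
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:tree}]
Put $\mathcal E_l=p_lL^2(\cM)$. The von Neumann algebra generated by $\fB$ is $\bigoplus_l\mathcal B(\mathcal E_l)$. Suppose that $\dim\cN p_1\ge3$. Choose $T\in p_i\cN p_1$ and $S\in p_j\cN p_1$ so that $p_1,S,T$ are linearly independent. Then neither $S$ nor $T$ lies in $\cN_0$. Fix an edge $a$ with $S_a\ne0$.

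We can arrange that $S_au\notin\C T_au$ for some vector $u$. Indeed, if there is no such vector, then $S_a=cT_a$ for a scalar $c\neq0$, and $i=j$. Replacing $T$ by $T-S/c$ we get $T_a=0$, and any $u$ with $S_au\ne0$ will do.

By Lemma \ref{l:span} and the minimality of $p_1$,
\begin{equation}\label{e:dense}
\sum_b(T^*)_bL^2(\cM)\quad\text{and}\quad\sum_b(S^*)_bL^2(\cM)\quad\text{are dense in }\mathcal E_1 .
\end{equation}
Let $w\in\mathcal E_j$. Some element of $\bigoplus_l\mathcal B(\mathcal E_l)$ sends $T_au$ to $0$ and $S_au$ to $w$. By Kaplansky's density theorem there is a bounded sequence $\beta_k\in\fB$ with $\beta_kT_au\to0$ and $\beta_kS_au\to w$. By (N2) and (N1),
$$N_a(\beta_k;(T^*)_bv,u)=N_b(1;\beta_kT_au,v)\longrightarrow0$$
for all $b$ and $v$. By (N1) the functions $N_a(\beta_k;\cdot\,,u)$ are subadditive and equicontinuous. So \eqref{e:dense} gives $N_a(\beta_k;v_0,u)\to0$ for every $v_0\in\mathcal E_1$. Take $v_0=(S^*)_bv$ and use (N2) again. We obtain
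\begin{equation}\label{e:zero}
N_b(1;w,v)=0\qquad\text{for all $b$, all $v$ and all }w\in\mathcal E_j .
\end{equation}

Now let $a$ and $u$ be arbitrary. By (N2) and \eqref{e:zero},
$$N_a(1;(S^*)_bv,u)=N_b(1;S_au,v)=0 .$$
In view of \eqref{e:dense}, this shows that \eqref{e:zero} also holds for $w\in\mathcal E_1$.

Finally let $v\in(1-z)\mathcal E_1$ and apply (N3) to $S^*$. Since $v\in\mathcal E_1$ and $Sv\in\mathcal E_j$, we have $\eta=0$. Hence $v$ is orthogonal to every $(S^*)_au$, and $v=0$ by \eqref{e:dense}. So $p_1\le z$, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We remove the factors of $\Om$ one at a time. Each step is controlled by the following proposition.

\begin{prop}\label{p:step}
Let $1\le k\le r$ and let $\rho_1,\dots,\rho_m$ be pairwise inequivalent irreducible representations of $B_k$. Suppose that none of them, viewed as a representation of $\G$, has a realization on $X_k$. Then
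$$\sum_{j=1}^m\dim\Hom_{B_{k-1}}(\rho_1,\rho_j)\le2 .$$
\end{prop}

Write $X=X_k$. A tree of bounded degree embeds equivariantly in a regular tree of even degree at least four: attach numbered copies of a rooted tree at each vertex. Likewise, the isometry group of $\mathbb H^n$ extends to a group of orientation preserving isometries of $\mathbb H^{n+1}$. In both cases the nearest point projection is equivariant, so the hypothesis is unaffected. We may therefore assume that $\G$ acts through $G$, where either
\begin{itemize}
\item $X$ is a regular tree of even degree at least four and $G=\operatorname{Aut}(X)$; or
\item $X=\mathbb H^n$ with $n\ge3$ and $G=SO^0(n,1)$.
\end{itemize}
Fix a point $x_0\in X$ and a point $\infty\in\partial X$, with stabilizer $G_\infty$. Null sets of $\partial X$ refer to the $G$-invariant measure class, and $L^2_0$ denotes functions of mean zero.

\begin{lem}\label{l:lattice}
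There are a cocompact lattice $\La\subset G$, an action of $\La$ on a countable tree $Y$, and Borel sets $E_a\subset\partial X$ indexed by its oriented edges, with the following properties, the first three up to null sets.
\begin{itemize}
\item[(i)] $E_{xa}=xE_a$, $E_{\bar a}=\partial X\setminus E_a$, and $E_a\subset E_b$ if $Y_a\subset Y_b$.
\item[(ii)] The sets $E_a$ separate points.
\item[(iii)] Each $\La_a$ acts freely on $\partial X$, with a Borel fundamental domain.
\item[(iv)] As a representation of $G_\infty$, the space $L^2_0(G/\La)$ is contained in a multiple of the left regular representation.
\end{itemize}
\end{lem}

\begin{proof}
If $X$ is a tree, let $\La$ be a free group with Cayley graph $Y=X$, and let $E_a$ be the set of ends of $Y_a$. Only (iv) needs proof. The space $L^2(G/\La)$ is a direct sum of irreducibles, and only the constants are fixed by a vertex stabilizer. By Ol'shanskii's classification \cite[Ch.~III]{FN}, an irreducible representation of $G$ with no such fixed vector is square integrable. So $L^2_0(G/\La)$ lies in a multiple of the regular representation of $G$, and hence of $G_\infty$.

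If $X=\mathbb H^n$, then by Millson \cite{Mi} there is a closed oriented manifold $\La\backslash X$ containing a closed embedded totally geodesic hypersurface. Its lifts form a locally finite family of disjoint hyperplanes. Let $Y$ be the dual tree and $E_a$ the boundary of the half-space corresponding to $a$. Property (i) is clear. Since the geodesic flow is ergodic, the ray from $x_0$ to almost every $\omega$ crosses infinitely many of the hyperplanes. The corresponding sets $E_a$ shrink to $\omega$, which proves (ii). The group $\La_a$ is torsion free and acts properly off the boundary of its hyperplane, which proves (iii).

For (iv), write $G_\infty=(SO(n-1)\times\R_+)\ltimes V$ with $V=\R^{n-1}$. By Moore's theorem \cite{Mo}, $V$ fixes no nonzero vector of $L^2_0(G/\La)$. The nontrivial characters of $V$ form a single orbit of $SO(n-1)\times\R_+$, with compact stabilizers. By Mackey's theory our representation is contained in a multiple of $\operatorname{Ind}_V^{G_\infty}\chi$, for $\chi\neq1$. The regular representation is itself a multiple of this one.
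\end{proof}

Put $\rho=\bigoplus_j\rho_j$, and let $p_j$ be the projection onto the $j$-th summand. Let $\cA$ be the commutant of $\rho(C(\Om_k))$. The $\G$-invariant elements of $\cA$ are the linear combinations of the $p_j$. The next lemma adapts an argument of Cowling and Steger \cite{CS}.

\begin{lem}\label{l:const}
If $f\in L^\infty(G/\La,\cA)$ satisfies $f(\gamma y)=\rho(\gamma)f(y)\rho(\gamma)^{-1}$ for all $\gamma\in\G$, then $f$ is constant.
\end{lem}

\begin{proof}
Disintegrate the space of $\rho$ over $\Om_k$, so that $\cA$ consists of the decomposable operators. For $\xi\in L^2(G/\La)$ put $f[\xi]_\omega=\int\xi(y)f(y)_\omega\,dy$. Choose a Borel map $s:\Om_k\to G$ such that $s(\omega)\infty$ is the last coordinate of $\omega$.

Use the left Haar measure of $G_\infty$. Right convolution by a continuous function of compact support is bounded on $L^2(G_\infty)$. So by (iv) there is a dense set of $\xi\in L_0^2(G/\La)$ for which
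$$\int_{G_\infty}|\langle g\xi,\xi'\rangle|^2dg\le C_\xi\|\xi'\|^2\qquad\text{for all }\xi'\in L^2(G/\La).$$
For such a $\xi$, and a Borel set $E\subset X$, define
$$\mu(E)_\omega=\int_{G_\infty}\1_E\big(s(\omega)gx_0\big)\,\big|f[s(\omega)g\xi]_\omega\big|^2\,dg .$$
Apply the preceding inequality to the coordinates of the function $y\mapsto f(s(\omega)y)_\omega\zeta$, for a vector $\zeta$ in the fibre. This gives $\|\mu(E)_\omega\|\le C_\xi\|f\|_\infty^2$. By left invariance $\mu$ does not depend on $s$, and so it is $\G$-covariant. Thus $\mu(X)$ is a combination of the $p_j$. If it were nonzero, a multiple of some $p_j\mu p_j$ would realize $\rho_j$ on $X$. Hence $\mu=0$.

By continuity in $g$, it follows that $f[s(\omega)\xi]_\omega=0$ for almost every $\omega$. Let $\xi$ run through a countable dense set. We conclude that, for almost every $\omega$, the function $y\mapsto f(y)_\omega$ is orthogonal to $L^2_0(G/\La)$.
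\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step}]
Let $\cM$ be the von Neumann algebra of bounded measurable functions $f$ on $G$, with values in the commutant of $\rho(C(\Om_{k-1}))$, such that
$$f(\gamma g)=\rho(\gamma)f(g)\rho(\gamma)^{-1}\qquad(\gamma\in\G).$$
Let $\La$ act by $(\alpha_xf)(g)=f(gx)$. Let $P$ be the spectral measure of $\rho$ on $\partial X$, and put $P_a(g)=P(gE_a)$.

If $E$ is null, then $P(gE)=0$ for almost every $g$, by Fubini's theorem. Hence (i) gives \eqref{e:P}, and (iii) gives \eqref{A}. By (ii), an element of $\cM$ commutes with all the $P_a$ exactly when it takes values in $\cA$. So Lemma \ref{l:const} shows that $\cN_0$ is spanned by the constant functions $p_1,\dots,p_m$.

Suppose that $p_1\le z$. By Lemma \ref{l:orbit}, $p_1$ is the orbit sum of some $K$. Normalize the Haar measure of $G$ so that $G/\La$ has volume one. Then $E\mapsto\int_G\1_E(gx_0)K(g)\,dg$ is a realization of $\rho_1$ on $X$, contrary to the hypothesis.

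Theorem \ref{t:tree} therefore gives $\dim\cN p_1\le2$. It remains to note that $\cN p_1$ contains $\bigoplus_j\Hom_{B_{k-1}}(\rho_1,\rho_j)$, as constant functions.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\cS_k$ be the set of classes of irreducible representations of $B_k$ which, as representations of $\G$, have no realization on any $X_i$. Since realizations can be compressed, an irreducible representation of $B_k$ that contains a member of $\cS_l$, with $l\le k$, belongs to $\cS_k$. By Proposition \ref{p:step}, every member of $\cS_k$ restricts to $B_{k-1}$ as a sum of at most two irreducibles.

Let $M_k$ be the matrix of multiplicities, indexed by $\cS_{k-1}\times\cS_k$. The entry of $M_k^\top M_k$ at $(\rho,\rho')$ is at most $\dim\Hom_{B_{k-1}}(\rho,\rho')$. So this symmetric nonnegative matrix has row sums at most $2$, and $\|M_k\|\le\sqrt2$ as an operator between $\ell^2$ spaces.

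By the first paragraph and induction, the entry of $M_1\cdots M_r$ at $(\pi,\rho)\in\cS_0\times\cS_r$ is $m(\pi,\rho)$. Every row and every column of this product has $\ell^2$ norm at most $2^{r/2}$.

The bound for rows is the inequality of Theorem \ref{T1}, and Lemma \ref{l:convex} describes the realizations. A perfect realization of $\pi$ is given by an irreducible $\rho$ with $m(\pi,\rho)=1$, and is determined by $\rho$. So there are at most $2^r$ of them.

If $\rho|_\G$ is principal, all the constituents met in the successive restrictions belong to the sets $\cS_k$. Thus $\rho|_\G$ is a finite sum of members of $\cS_0$. Its commutant has dimension $\sum_\pi m(\pi,\rho)^2$, and the bound for columns gives Theorem \ref{T2}.
\end{proof}

\begin{coro}\label{c:one}
Let $r=1$. Every irreducible principal representation which has a boundary realization satisfies monotony, duplicity or oddity. This applies to all irreducible tempered representations of a finitely generated non-abelian free group.
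\end{coro}

\begin{proof}
By Theorem \ref{T1}, $\pi$ occurs in one or two irreducible boundary representations, with multiplicity one. In the first case the realization is unique. In the second, Proposition \ref{p:step} shows that both are irreducible under $\G$. So the realizations form a segment with perfect endpoints.
\end{proof}

\section{Computation of Matrix Coefficients}\label{s:comp}

We return to the setting of Section \ref{s:tree} and prove Proposition \ref{p:N} when $\cM$ has a faithful normal semifinite $\alpha$-invariant trace $\tr$.

Let $\cR=\cM\rtimes\La$, with canonical unitaries $\lambda_x$ and trace $\tau$. We compute in the algebra of $\tau$-measurable operators \cite{FK}. The \emph{rank} $\rk A$ is the trace of the left, or equivalently the right, support of $A$. It is subadditive and does not increase under multiplication on either side. A product of two elements of $L^2(\cR)$ lies in $L^1(\cR)$, and its Fourier coefficients are given by convolution. Elements of $L^1(\cR)+L^2(\cR)$ are determined by their coefficients.

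\subsection{Half Coefficients}

A \emph{series} is a formal sum $F=\sum_xF(x)\lambda_x$ with $F(x)\in L^2(\cM)$. Its adjoint is given by $F^*(x)=\alpha_x(F(x^{-1})^*)$. Fix a vertex $o\in Y$ and put $|x|=d(o,xo)$. We write $F\equiv F'$ if $F(x)=F'(x)$ whenever $|x|$ is large enough.

The algebra $\fB$ acts on series by
$$F\mapsto Fm,\qquad U_xF=F\lambda_x^{-1},\qquad (R_aF)(x)=\1[o\in Y_{xa}]\,F(x).$$
This action respects $\equiv$ and restricts to a $*$-representation on $L^2(\cR)$. Since $U_xR_a=R_{xa}U_x$ on series, each $\beta\in\fB$ acts as a finite sum of operators
\begin{equation}\label{e:form}
F\mapsto(R_{b_1}\cdots R_{b_k}F)\,m\lambda_y .
\end{equation}

Call $F$ \emph{moderate} if $\sup_l\sum_{|x|=l}\|F(x)\|_2^2<\infty$. This property is preserved by adjoints, by $\fB$, and by left multiplication by $m\lambda_y$. For moderate $F$, the series
$$F_\eps=\sum_xe^{-\eps|x|}F(x)\lambda_x$$
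lies in $L^2(\cR)$ and has norm $O(\eps^{-1/2})$. Consequently:
\begin{equation}\label{e:weight}
\begin{gathered}\text{changing $|x|$ in the exponent by a bounded function of $x$}\\ \text{changes $F_\eps$ by $O(\eps^{1/2})$ in $L^2(\cR)$.}\end{gathered}
\end{equation}

Let $\fm$ be the ideal of elements of $\cM$ whose support has finite trace. Let $\fm_a=\fm_{\bar a}$ be the space of those $u\in\fm$ for which $uu^*$ is integrable for $\La_a$. It is stable under left multiplication by $P_a$ and by $\cN$. It contains $K^{1/2}\fm$ whenever $K$ is integrable for $\La_a$, so it is dense in $L^2(\cM)$ by \eqref{A}.

\begin{defn}
For $v\in\fm$ and $u\in\fm_a$, the \emph{coefficient} and the \emph{half coefficient} are the series
$$\phi(v,u)=\sum_xv^*\alpha_x(u)\lambda_x,\qquad F_a(v,u)=\sum_{x\in\Sigma}v^*\alpha_x(P_au)\lambda_x,$$
where $\Sigma=\{x: o\notin Y_{xa}\}$.
\end{defn}

Let $a_+$ be the terminal vertex of $a$, and put $\ell(x)=d(o,xa_+)$. For $x\in\Sigma$ with a given value of $\ell(x)$, the half-trees $Y_{xa}$ are equal or disjoint. Hence, if $u=P_au$,
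\begin{equation}\label{e:level}
\sum_{x\in\Sigma,\ \ell(x)=l}\alpha_x(uu^*)\le\kappa:=\Big\|\sum_{x\in\La_a}\alpha_x(uu^*)\Big\| .
\end{equation}
It follows that half coefficients are moderate.

\begin{lem}
Let $T\in\cN$, $\beta\in\fB$, $u\in\fm_a$, $v\in\fm_b$ and $w\in\fm$. Then
\begin{align}
F_a\big((T^*)_bv,u\big)&\equiv F_b(T_au,v)^*,\label{e:I}\\
\beta\big(F_b(w,v)^*\big)&\equiv F_b(\beta w,v)^*,\label{e:II}\\
\phi(w,T_au)&=F_a(T^*w,u)-F_a(w,TP_au)+F_{\bar a}(w,TP_au).\label{e:III}
\end{align}
\end{lem}

\begin{proof}
From the definitions,
\begin{equation}\label{e:adj}
F_b(w,v)^*(x)=\1[xo\notin Y_b]\;v^*P_b\,\alpha_x(w).
\end{equation}
For large $|x|$ the edges $b$ and $xa$ are far apart, the first being near $o$ and the second near $xo$. If $xo\notin Y_b$, then $Y_b$ lies on the same side of $xa$ as $o$. If $o\notin Y_{xa}$, then $Y_{xa}$ lies on the same side of $b$ as $xo$. By \eqref{e:P},
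\begin{align*}
P_bP_{xa}&=\1[o\in Y_{xa}]\,P_b&&\text{if }xo\notin Y_b,\\
P_bP_{xa}&=\1[xo\in Y_b]\,P_{xa}&&\text{if }o\notin Y_{xa}.
\end{align*}
Therefore, for large $|x|$, both sides of \eqref{e:I} have the coefficient
$$\1[o\notin Y_{xa}]\,\1[xo\notin Y_b]\;v^*P_bTP_{xa}\alpha_x(u).$$

It is enough to check \eqref{e:II} on the generators of $\fB$. For $\beta=R_a$ it follows from \eqref{e:adj} and the first formula above. For right multiplications it is immediate. For $\beta=U_y$ it holds because $xo$ and $xyo$ lie on the same side of $b$ when $|x|$ is large.

For \eqref{e:III}, note that $o$ lies in exactly one of $Y_{xa}$ and $Y_{x\bar a}$. If $o\notin Y_{x\bar a}$, the coefficient on the left is that of the last term. If $o\notin Y_{xa}$, write $T_au=TP_au-P_aTP_au$.
\end{proof}

\subsection{A Weak Type Estimate}

\begin{defn}
For $A\in L^2(\cR)$ and $t>0$ put
$$|A|_t=\inf\big\{t^{-1/2}\|A'\|_2+t\,\rk A''+|\tau(A'')|\big\},$$
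the infimum being over the decompositions $A=A'+A''$ in $L^2(\cR)$ with $A''$ of finite rank. For a moderate series put
$$N(F)=\limsup_{t\to\infty}\ \limsup_{\eps\to0}\ |F_\eps|_t .$$
\end{defn}

The function $N$ is subadditive, $N(F^*)=N(-F)=N(F)$, and $N$ vanishes on $L^2(\cR)$. So $N(F)=N(F')$ whenever $F$ and $F'$ are moderate and $F\equiv F'$.

In this subsection we fix $a$, $v\in\fm$ and $u=P_au\in\fm_a$, and we keep the notation of \eqref{e:level}. For $L\ge1$ put
$$\ell'(y)=d(a_+,ya_+),\qquad\Sigma_L=\{y:\ Y_{ya}\subset Y_a,\ \ell'(y)\ge L\}.$$
If $x\in\Sigma$ and $y\in\Sigma_L$, then $xy\in\Sigma$ and $\ell(xy)=\ell(x)+\ell'(y)$. This statement, and \eqref{e:level}, remain true when $(\Sigma,\ell)$ is replaced by $(\Sigma_L,\ell')$. Finally put
$$F^\eps=\sum_{x\in\Sigma}e^{-\eps\ell(x)}v^*\alpha_x(u)\lambda_x\in L^2(\cR).$$

\begin{lem}\label{l:den}
Let $t>2L\kappa$ and $\eps>0$. There are $n,c\in L^2(\cR)$, with $c$ supported on $\Sigma_L$, such that
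$$F^\eps=n+F^\eps c,\qquad\|n\|_2^2\le t\|v\|_2^2,\qquad\|c\|_2^2\le\|u\|_2^2/t .$$
\end{lem}

\begin{proof}
Put
$$h=t^{-1}\sum_{y\in\Sigma_L}e^{-\eps\ell'(y)}u^*\alpha_y(u)\lambda_y\in L^2(\cR).$$
For $n\in L^2(\cR)$ supported on $\Sigma$, define
$$w_l=\sum_{x\in\Sigma,\ \ell(x)=l}\alpha_x(u)\,n(x)^*,\qquad w=\sum_le^{-\eps l}w_l .$$
By \eqref{e:level}, $\sum_l\|w_l\|_2^2\le\kappa\|n\|_2^2$.

Let $x,x'\in\Sigma$ with $\ell(x)\ge\ell(x')+L$. Either $x'^{-1}x\in\Sigma_L$, or the half-trees $Y_{xa}$ and $Y_{x'a}$ are disjoint. In the second case $\alpha_{x'}(u)^*\alpha_x(u)=0$. Hence $nh$ is supported on $\Sigma$, where
$$(nh)(x)=t^{-1}\sum_{l\le\ell(x)-L}e^{-\eps(\ell(x)-l)}\,w_l^*\,\alpha_x(u).$$
By \eqref{e:level} again, $n\mapsto nh$ is a bounded operator on the space of such $n$. Moreover
\begin{align*}
2t\re\langle nh,n\rangle&=\sum_{|l-l'|\ge L}e^{-\eps|l-l'|}\langle w_l,w_{l'}\rangle\\
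&\ge\sum_{l,l'}e^{-\eps|l-l'|}\langle w_l,w_{l'}\rangle-2L\kappa\|n\|_2^2\ \ge\ \|w\|_2^2-t\|n\|_2^2 .
\end{align*}
The last step holds because the kernel $e^{-\eps|l-l'|}-e^{-\eps l}e^{-\eps l'}$ on $l,l'\ge0$ is positive semidefinite: it is a Schur complement of the kernel $e^{-\eps|l-l'|}$. Thus
$$\re\langle n+nh,n\rangle\ge\tfrac12\|n\|_2^2+\tfrac1{2t}\|w\|_2^2 .$$
So the equation $n+nh=F^\eps$ has a unique solution supported on $\Sigma$. For this solution the left side above equals
$$\re\langle F^\eps,n\rangle=\re\langle w,v\rangle\le\tfrac t2\|v\|_2^2+\tfrac1{2t}\|w\|_2^2,$$
whence $\|n\|_2^2\le t\|v\|_2^2$.

Repeat the argument with $(\Sigma_L,\ell')$ in place of $(\Sigma,\ell)$ and $u/t$ in place of $v$. It gives a unique $c$ supported on $\Sigma_L$ with $c+ch=h$, and $\|c\|_2^2\le\|u\|_2^2/t$. Thus $(1-c)(1+h)=1$.

Let $q$ be the support of $u^*u$. Then $h=qhq$, and $c=qcq$ by the equation and its uniqueness. The algebra $q\cR q$ has a finite trace, so one-sided inverses of its affiliated operators are two-sided. Hence $(1+h)(1-c)=1$, and $F^\eps(1-c)=n(1+h)(1-c)=n$.
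\end{proof}

Let $p=\1_{[0,1/2]}(|c|)$ and $Z=(1-cp)^{-1}$. Then $\|Z\|\le2$ and $\tau(1-p)\le4\|c\|_2^2$, and Lemma \ref{l:den} gives
\begin{equation}\label{e:CZ}
F^\eps=nZ+F^\eps c(1-p)Z .
\end{equation}
The first term has $L^2$ norm at most $2\sqrt t\,\|v\|_2$. The second has rank at most $4\|u\|_2^2/t$.

The essential point of the next lemma is that it involves only the norm of $\beta$.

\begin{lem}\label{l:weak}
For $\beta\in\fB$ and $\delta=\|\beta\|\,\|v\|_2\|u\|_2$,
$$N\big(\beta F_a(v,u)\big)\le3\sqrt\delta+7\delta .$$
\end{lem}

\begin{proof}
After rescaling we may assume that $\|\beta\|=1$ and $\|u\|_2=\|v\|_2=\sqrt\delta$. By \eqref{e:weight} it suffices to estimate $|\beta F^\eps|_t$ for large $t$. Write $\beta$ as a sum of operators \eqref{e:form}. We choose $L$ large in terms of the finitely many edges $b$ and group elements which occur, and apply Lemma \ref{l:den}.

Let $x\in\Sigma$ and $y\in\Sigma_L$. For large $L$ the edge $yb$ lies deep inside $Y_a$, and so does not separate $o$ from the vertex $x^{-1}o\in Y_{\bar a}$. Hence $o\in Y_{xyb}$ if and only if $o\in Y_{yb}$. Thus $R_b(F^\eps c')=F^\eps R_b(c')$ for any $c'$ supported on $\Sigma_L$. It follows that
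$$\beta F^\eps=\beta n+F^\eps d,\qquad\text{where }d=\beta c .$$
Also $\ell(xy)>L$. So for large $L$ the coefficient of $F^\eps d$ at the identity vanishes, that is, $\tau(F^\eps d)=0$.

We have $\|n\|_2\le\sqrt{t\delta}$ and $\|d\|_2\le\|c\|_2\le\sqrt{\delta/t}$. Let $p'=\1_{[0,1]}(|d|)$, so that $\tau(1-p')\le\delta/t$. Write $\beta F^\eps=A'+A''$, where
$$A'=\beta n+nZdp',\qquad A''=F^\eps d-nZdp' .$$
Then $\|A'\|_2\le3\sqrt{t\delta}$ and $|\tau(A'')|\le2\|n\|_2\|d\|_2\le2\delta$. By \eqref{e:CZ},
$$A''=nZd(1-p')+F^\eps c(1-p)Zd,$$
and this has rank at most $5\delta/t$.
\end{proof}

\subsection{The Non-Integrable Part}

\begin{lem}\label{l:peak}
Let $v\in\fm$ with $zv=0$. There are finitely supported families $(m_x)_{x\in\La}$ in $\fm$ for which both $\sum_x\|m_x\|_2^2$ and $\|v-\sum_x\alpha_x(v)m_x\|_2$ are arbitrarily small.
\end{lem}

\begin{proof}
The pairs $\big((m_x),\sum_x\alpha_x(v)m_x\big)$ form a subspace of $\ell^2(\La,L^2(\cM))\oplus L^2(\cM)$. We must show that $(0,v)$ is in its closure. Let $\big((k_x),w\big)$ be orthogonal to this subspace. Then $\alpha_x(v)^*w=-k_x$, and so
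$$D(w):=\sum_x\|\alpha_x(v)^*w\|_2^2<\infty .$$
The closed quadratic form $D$ is invariant under $\La$ and under right multiplication by unitaries. Its spectral projections $q_s$ for the intervals $[0,s]$ therefore belong to $\cN$, and $q_sw\to w$. The orbit sum of $q_svv^*q_s$ is at most $s$. Hence $q_sv=zq_sv=q_szv=0$, and $\langle v,w\rangle=0$, as required.
\end{proof}

\begin{lem}\label{l:lower}
Let $T\in\cN$, $u\in\fm_a$ and $v\in\fm$ with $zv=0$. Then
$$|\langle T_au,v\rangle|\le\eta+\eta^{3/2},\qquad\text{where }\eta=N\big(\phi(v,T_au)\big).$$
\end{lem}

\begin{proof}
For $w\in\fm$ put $\Phi(w)=\phi(w,T_au)$. By \eqref{e:III} this series is moderate. By \eqref{e:III}, \eqref{e:weight} and \eqref{e:CZ} with $L=1$, there is a constant $C$, depending only on $u$ and $T$, such that for all $t\ge C$ and all $w\in\fm$
\begin{equation}\label{e:unif}
\Phi(w)_\eps=A'+A'',\qquad\limsup_{\eps\to0}\|A'\|_2\le C\sqrt t\,\|w\|_2,\qquad\rk A''\le C/t .
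\end{equation}

We claim that for every $\theta>0$ and all small enough $\eps$,
\begin{equation}\label{e:small}
\Phi(v)_\eps=B'+B'',\qquad\|B'\|_1\le\theta,\qquad\rk B''\le\theta .
\end{equation}
Let $(m_x)$ be as in Lemma \ref{l:peak}, and put $h=\sum_xm_x^*\lambda_x$ and $v'=v-\sum_x\alpha_x(v)m_x$. Then $\Phi(v)=\Phi(v')+h\Phi(v)$. So by \eqref{e:weight},
$$\Phi(v)_\eps=\Phi(v')_\eps+h\,\Phi(v)_\eps+o(1)\qquad\text{in }L^2(\cR).$$
By \eqref{e:unif} and Chebyshev's inequality, $\Phi(v)_\eps$ is, for small $\eps$, the sum of an operator of norm at most $t$ and one of rank $O(1/t)$. Apply \eqref{e:unif} to $v'$ as well. We find that, up to an operator of rank $O(1/t)$, the $L^2$ norm of $\Phi(v)_\eps$ is at most
$$C\sqrt t\,\|v'\|_2+t\|h\|_2+o(1).$$
The constant in $O(1/t)$ is independent of $h$. Choose first $t$ and then $h$, so as to make both the rank and the norm small. The left support of $\Phi(v)_\eps$ lies under the support of $v^*v$, a fixed projection of finite trace. Multiplying by it, we turn the $L^2$ bound into an $L^1$ bound. This proves \eqref{e:small}.

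Now let $\eta'>\eta$, and fix $t$ with $\limsup_{\eps\to0}|\Phi(v)_\eps|_t<\eta'$. For small $\eps$ we have both \eqref{e:small} and a decomposition $\Phi(v)_\eps=A'+A''$ with
$$\|A'\|_2\le\eta'\sqrt t,\qquad\rk A''\le\eta'/t,\qquad|\tau(A'')|\le\eta' .$$
Let $q$ be the left support of $A'-B'=B''-A''$. Then $\tau(q)\le\theta+\eta'/t$ and $A'=qA'+(1-q)B'$. Hence
$$|\langle T_au,v\rangle|=|\tau(\Phi(v)_\eps)|\le\eta'+\eta'\sqrt t\,(\theta+\eta'/t)^{1/2}+\theta .$$
Let $\theta\to0$ and then $\eta'\to\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:N} when there is an invariant trace]
For $v\in\fm$ and $u\in\fm_a$ define
$$N_a(\beta;v,u)=N\big(\beta F_a(v,u)\big).$$
Since $F_a(v,u)=F_a(v,P_au)$, Lemma \ref{l:weak} gives (N1) for such vectors. So $N_a(\beta;\cdot,\cdot)$ is uniformly continuous on bounded sets, and it extends to $L^2(\cM)\times L^2(\cM)$. It suffices to check the other two properties on dense subspaces. There (N2) follows from \eqref{e:I}, \eqref{e:II} and $N(F^*)=N(F)$, while (N3) follows from \eqref{e:III} and Lemma \ref{l:lower}.
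\end{proof}

\section{Appendix}

It remains to remove the assumption that there is an invariant trace. We use the continuous core $\widetilde\cM\supset\cM$; see \cite{FT} and \cite[Ch.~XII]{Ta} for the facts recalled here. The core has a trace $\tr$ and a flow $\theta$, with fixed point algebra $\cM$, such that $\tr\circ\,\theta_s=e^{-s}\tr$. The action $\alpha$ extends to it, preserves $\tr$, and commutes with $\theta$.

Conditions \eqref{e:P} and \eqref{A} pass to $\widetilde\cM$, so Section \ref{s:comp} applies there. We mark the resulting objects with a tilde. The first lemma is a noncommutative form of Maharam's recurrence theorem \cite{Mah}.

\begin{lem}\label{l:maharam}
$\tilde z=z$.
\end{lem}

\begin{proof}
Clearly $\tilde z\ge z$, and $\tilde z$ is $\theta$-invariant. Suppose that $p=\tilde z-z$ is nonzero. By Lemma \ref{l:orbit} it is the orbit sum of some $K_0\in\widetilde\cM$. If $K_1$ is any element with the same orbit sum, and $S\in p\widetilde\cN p$, then
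$$\tr(S^*SK_0)=\sum_x\tr\big(SK_0S^*\alpha_x(K_1)\big)=\sum_x\tr\big(S\alpha_x^{-1}(K_0)S^*K_1\big)=\tr(SS^*K_1).$$
Here $\tr(AB)$ means $\tr(A^{1/2}BA^{1/2})$ for positive $A,B$. So $\Tr=\tr(\,\cdot\,K_0)$ is a faithful normal trace on $p\widetilde\cN p$, independent of the choice of $K_0$. In particular $\Tr\circ\,\theta_s=e^{-s}\Tr$.

If $0\le K\le K_0$, the orbit sum of $K$ has trace $\Tr$ equal to $\tr K$. Hence there is a projection $q$ with $0<\Tr q<\infty$. The projection $q'=\bigvee_{j\ge0}\theta_j(q)$ also has finite positive trace, and $\theta_1(q')\le q'$. Thus $q''=q'-\theta_1(q')$ is nonzero, and its translates $\theta_j(q'')$, $j\in\mathbb Z$, are mutually orthogonal. It follows that
$$K=\int_\R\theta_s(q''K_0q'')\,ds$$
is a nonzero element of $\cM$, with orbit sum $\int_\R\theta_s(q'')\,ds\le p$. This contradicts $pz=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:N} in general]
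Fix a faithful normal state $\psi$ on $\cM$, with modular group $\sigma$. We identify $L^2(\widetilde\cM)$ with $L^2(\R,L^2(\cM))$ in the standard way, a function $\xi$ standing for $\int\xi(s)\psi^{is}ds$. For $m\in\cM$ and $x\in\La$,
\begin{gather*}
(m\xi)(s)=m\,\xi(s),\qquad(\xi m)(s)=\xi(s)\,\sigma_s(m),\\
(\alpha_x\xi)(s)=\alpha_x(\xi(s))\,[D(\psi\circ\alpha_x^{-1}):D\psi]_s .
\end{gather*}
Let $f_k$ be a unit vector of $L^2(\R)$ supported in $[-1/k,1/k]$, and put $J_ku=f_k\otimes u$. The isometries $J_k$ commute with left multiplication by $\cM$. The modular group and the Connes cocycles are $*$-strongly continuous and are trivial at $s=0$. Therefore
$$\|\beta J_ku-J_k\beta u\|_2\longrightarrow0\qquad(\beta\in\fB,\ u\in L^2(\cM)).$$

The natural map $\fB\to\widetilde\fB$ does not increase norms. Define, along a fixed free ultrafilter,
$$N_a(\beta;v,u)=\lim_k\widetilde N_a(\beta;J_kv,J_ku).$$
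Property (N1) is inherited. Property (N2) follows from the limit displayed above and the uniform continuity given by (N1). Finally, if $zv=0$ then $\tilde zJ_kv=0$ by Lemma \ref{l:maharam}, so (N3) is inherited as well.
\end{proof}

\end{document}
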